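\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Near-linear digit counts in almost all powers of an integer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Once a base $b\ge 2$ is fixed, a positive integer $m$ becomes a word in the digits $0,\dotsc,b-1$, and one can ask how the arithmetic of $m$ shows in this word. The simplest statistic of the word is its \textbf{weight} $z_b(m)$, the number of nonzero digits, which agrees with the digit sum up to a factor of $b-1$. The weight also has a geometric counterpart. If signs are allowed, the least number of powers of $b$ needed to write $m$ is the word length of $m$ in the Cayley graph of $\Z$ generated by these powers \cite{Na11}.

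Two nonzero numbers $a$ and $b$ are \textbf{multiplicatively independent} if $a^ib^j=1$ holds only for the integers $i=j=0$. For such integers $a,b\ge2$, the digits of $a^n$ in base $b$ are expected to look random, so that $z_b(a^n)$ should grow linearly in $n$. A well-known instance of this expectation is the conjecture of Erd\H{o}s that $2^n$ has a ternary digit $2$ for every $n>8$ \cite{Er79}. Senge and Straus proved that $z_b(a^n)$ tends to infinity \cite{SS73}. Using linear forms in logarithms, Stewart obtained a lower bound of order $\log n/\log\log n$, and he proved a similar bound for linear recurrences such as the Fibonacci numbers \cite{St80}.

More is known if some exponents may be discarded, but the methods see only the two ends of the word. The leading digits of $a^n$ are governed by an irrational rotation and the trailing digits by congruences, and this gives control of about $\log n$ digits; see Lagarias \cite{La09} and Dupuy and Weirich \cite{DW16}. Kaneko and Stoll obtained lower bounds of order $\log n$, for infinitely many $n$, on the number of occurrences of a prescribed word \cite{KS18}. Exponential sums modulo prime powers, in the tradition of Korobov \cite{Ko72}, reach about $(\log n)^{3/2}$ trailing digits. Kerr, M\'erai and Shparlinski attained this range even for Mersenne numbers with prime exponents \cite{KMS22}. All of these results concern a polylogarithmic number of digits out of roughly $n\log_b a$. As far as we know, it has been open whether $z_2(3^n)$, or the decimal digit sum of $2^n$, exceeds $n^\delta$ infinitely often for some $\delta>0$.

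We answer this question by showing that the exponent of growth is $1$ for almost all $n$. Here \textbf{almost all} means all outside a set of natural density zero.

\begin{theorem}\label{main}
Let $a,b\ge2$ be multiplicatively independent integers, and let $\varepsilon>0$. There is a constant $C=C(a,b,\varepsilon)$ such that for all positive integers $x$ and $N$,
$$\sum_{n=0}^{N-1}\frac{1}{z_b(xa^n)}\le CN^{\varepsilon}.$$
Hence, for every $Y\geq 1$, at most $CYN^\varepsilon$ exponents $n<N$ satisfy $z_b(xa^n)\le Y$. In particular, for every $\delta>0$ we have $z_b(a^n)\ge n^{1-\delta}$ for almost all $n$.
\end{theorem}

Since $z_b(a^n)\le n\log_ba+1$, the count of exceptional exponents is sharp up to the factor $CN^\varepsilon$ throughout the range $1\le Y\le N$. We obtain the same exponent for each individual digit, and indeed for each word.

\begin{theorem}\label{words}
Let $a,b\ge 2$ be multiplicatively independent integers, let $w$ be a nonempty word in the digits $0,\dotsc,b-1$, and let $\delta>0$. For almost all $n$, the word $w$ occurs at least $n^{1-\delta}$ times in the base $b$ expansion of $a^n$.
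\end{theorem}

For example, the ternary digit $2$ in the problem of Erd\H{o}s occurs $n^{1-o(1)}$ times in almost all powers $2^n$. We also prove analogues of the last assertion of Theorem \ref{main} for the digits of Fibonacci numbers and for the Zeckendorf expansion of $a^n$ (Corollary \ref{fib}).

Our polynomial formulation is adapted from the work of Choi, Ho and Pengitore on the growth of torus bundle groups \cite{CHP20}, which builds on that of Parry \cite{Pa07}. They view word length as a minimization over Laurent polynomials modulo a fixed polynomial, and they choose canonical reduced representatives. They then determine how far a representative is disturbed when $1$ is added, and count by a recursion. Our argument has a similar outline, with multiplication by $a$ in place of addition of $1$, although we need none of their theorems. The arithmetic input is a theorem of Evertse \cite{Ev84}, a consequence of the Subspace Theorem. Applying the Subspace Theorem to a whole expansion with long gaps is a familiar idea; see for instance \cite{BK18}. The new step is to apply it inside windows of every size and position, and to combine the gains by a recursion on the scale.

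The constant in Theorem \ref{main} is not effective. Our method neither removes $\delta$ nor improves Stewart's bound for an individual exponent, so the following folklore statement remains open.

\begin{conjecture}
If $a,b\ge2$ are multiplicatively independent, then there is $c>0$ with $z_b(a^n)\ge cn$ for all $n$.
\end{conjecture}

The paper is arranged as follows. In section 2, we restate the problem for Laurent polynomials evaluated at an algebraic base. In section 3, we define reduced polynomials and bound the carries created by multiplication. In section 4, we show that two powers can both be sparse around a nonzero digit only if their exponents are close. This leads to a recursive inequality in section 5, from which Theorem \ref{main} follows. In section 6, we combine this with Host's equidistribution theorem to prove Theorem \ref{words}.

\section{Expansions in an algebraic base}

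In this section, we describe the general setting and fix our conventions on heights. The following data are fixed until the end of the proof of Theorem \ref{general}, and all constants may depend on them.
\begin{itemize}
\item A nonzero algebraic number $\beta$ with no conjugate on the unit circle. Its primitive minimal polynomial is $f\in\Z[X]$.
\item Algebraic numbers $e_1,\dotsc,e_r$ that are linearly independent over $\Q(\beta)$. We put $\Lambda=\bigoplus_k\Z e_k$ and $M=\bigoplus_k\Z[\beta,\beta^{-1}]e_k$.
\item A nonzero algebraic number $\alpha$ such that $\alpha M\subseteq M$ and $\alpha,\beta$ are multiplicatively independent.
\end{itemize}
For Theorems \ref{main} and \ref{words} it suffices to take $\beta=b$, $\Lambda=\Z$, $M=\Z[1/b]$ and $\alpha=a$. When $\Lambda=\Z$ and $f=X^2-(2k+1)X+1$ with $k\geq 2$, the module $M$ is the fiber $\Z^2$ of the groups in \cite{CHP20}.

\subsection{Length of elements in $M$}
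We write $|\cdot|$ for the $\ell^1$ norm on $\Lambda\otimes\R$ in the basis $e_1,\dotsc,e_r$. For a Laurent polynomial $P=\sum_jc_jX^j$ with coefficients in $\Lambda$, we put
$$\|P\|_1=\sum_j|c_j|,\qquad \|P\|_\infty=\max_j|c_j|,\qquad \supp P=\{j: c_j\ne0\}.$$
We say that $P$ \textbf{represents} the element $P(\beta)\in M$. By Gauss's lemma, two polynomials represent the same element exactly when their difference is $fQ$ for a Laurent polynomial $Q$ with coefficients in $\Lambda$. The \textbf{length} $\ell(y)$ of $y\in M$ is the least value of $\|P\|_1$ over the representatives of $y$. We will prove the following.

\begin{theorem}\label{general}
For every $\varepsilon>0$ there is $C$ such that for all nonzero $x\in M$ and all $N\ge1$,
$$\sum_{n=0}^{N-1}\frac1{\ell(\alpha^nx)}\le CN^\varepsilon.$$
\end{theorem}

In base $b$, the usual expansion of a positive integer $m$ shows that $\ell(m)\le(b-1)z_b(m)$. Thus Theorem \ref{main} is a consequence of Theorem \ref{general}.

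\subsection{Heights}
Let $\Bbbk$ be a number field containing $\alpha,\beta,e_1,\dotsc,e_r$. We normalize its absolute values $|\cdot|_v$ so that the product formula holds and
$$h(y_1:\dotsb:y_k)=\sum_v\log\max_l|y_l|_v$$
is the absolute logarithmic \textbf{height}. We write $h(y)=h(1:y)$. For nonzero arguments, we have the standard relations
$$h(yy')\le h(y)+h(y'),\qquad h(1/y)=h(y),\qquad h(y_i/y_j)\le h(y_1:\dotsb:y_k).$$

Fix a finite set $S$ of places, containing the archimedean ones, such that $\alpha$ and $\beta$ are $S$-units and the $e_k$ are $S$-integers. Then $M$ consists of $S$-integers. The homomorphism $u\mapsto(\log|u|_v)_{v\in S}$ on the $S$-units has finite kernel and discrete image. By multiplicative independence, the images of $\alpha$ and $\beta$ generate a discrete group of rank two, so they are linearly independent over $\R$. As $h(u)=\frac12\sum_{v\in S}\bigl|\log|u|_v\bigr|$ for an $S$-unit $u$, there is $0<\kappa\le1$ such that
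\begin{equation}\label{norm}
h(\alpha^i\beta^j)\ge\kappa(|i|+|j|)\qquad\text{for all }i,j\in\Z.
\end{equation}

\section{Reduced polynomials}

In this section, we choose one representative for each element of $M$. We only need it to be minimal up to a constant factor, so we can obtain it by a division with rounding. This device is familiar from symbolic codings of expansive automorphisms, as in \cite{ES97}.

Since $f$ has no zero on the unit circle, $1/f$ has a Laurent expansion $g=\sum_{j\in\Z}g_jX^j$ there. The $g_j$ are real, and $g_j=O(\lambda^{|j|})$ for some $0<\lambda<1$. For a Laurent polynomial $P$, the series $gP$ has coefficients in $\Lambda\otimes\R$ that tend to zero in both directions. Let $[gP]$ be the Laurent polynomial obtained by applying $s\mapsto\lfloor s+\frac12\rfloor$ to every coordinate of every coefficient.

\begin{definition}
Let $P$ represent $y\in M$. The \textbf{reduced polynomial} of $y$ is
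$$\rho(y)=P-f\cdot[gP]=f\cdot(gP-[gP]).$$
We write $Z(y)=\supp\rho(y)$.
\end{definition}

The identity $[g(P+fQ)]=[gP]+Q$ shows that $\rho(y)$ does not depend on $P$. It represents $y$, and $Z(y)$ is empty exactly when $y=0$. For example, in base $10$ we have $\rho(999)=X^3-1$.

\begin{lemma}\label{reduced}
There is an integer $D\ge1$ such that the following hold for all $y\in M$.
\begin{enumerate}
\item We have $\|\rho(y)\|_\infty\le D$ and $\|\rho(y)\|_1\le D\,\ell(y)$.
\item Let $j\in Z(y)$. Let $Q$ be the sum of some of the terms of $\rho(y)$, including all those with exponent in $[j-D,j+D]$. Then $Q(\beta)\ne0$.
\item For every $i\ge0$, each point of $Z(\alpha^iy)$ is within distance $Di$ of a point of $Z(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In absolute value, each coordinate of $gP-[gP]$ is at most $\frac12$ and is also at most the corresponding coordinate of $gP$. Hence
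$$\|\rho(y)\|_\infty\le D_0:=r\|f\|_1,\qquad \|\rho(y)\|_1\le\|f\|_1\|g\|_1\|P\|_1.$$
Taking $P$ minimal gives (1).

We next claim that there is a constant $C_0$ such that, if $P$ represents $y$ and $j\in Z(y)$, then
\begin{equation}\label{local}
\dist(j,\supp P)\le C_0(1+\log\|P\|_\infty).
\end{equation}
Let $d$ be this distance, and assume that $d>0$. The coefficients of $gP$ with exponents in $[j-\deg f,j]$ have norm $O(\lambda^d\|P\|_\infty)$. If all of them had norm less than $\frac12$, then the coefficient of $X^j$ would vanish in both $P$ and $f\cdot[gP]$, contrary to $j\in Z(y)$. So $\lambda^d\|P\|_\infty$ is bounded below by a positive constant, which proves \eqref{local}.

For (2), suppose that $Q(\beta)=0$. Then $\rho(y)-Q$ represents $y$, has coefficients of norm at most $D_0$, and has no exponent in $[j-D,j+D]$. This contradicts \eqref{local} once $D\geq C_0(1+\log D_0)$.

For (3), we may assume that $i\ge1$. Choosing a representative of each $\alpha e_k$ gives an $r\times r$ matrix $G$ over $\Z[X,X^{-1}]$ such that $G^i\rho(y)$ represents $\alpha^iy$. For a constant $C_1\geq 1$, the coefficients of this polynomial have norm at most $D_0C_1^i$, and its exponents lie within $C_1i$ of $Z(y)$. Applying \eqref{local} to $\alpha^iy$ gives (3) for large enough $D$.
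\end{proof}

\subsection{Carries}
If we cut the reduced polynomials of $y$ and $\alpha^iy$ at the same place, the lower parts need not differ by the factor $\alpha^i$. We now bound the error. Let $P_{<u}$ and $P_{\ge u}$ denote the parts of $P$ with exponents less than $u$ and at least $u$, respectively.

\begin{definition}
Let $y\in M$ and $i\ge1$, and put $P=\rho(y)$ and $P'=\rho(\alpha^iy)$. The \textbf{carry} at $u\in\Z$ is the element
\begin{equation}\label{carry}
\gamma_u=\beta^{-u}\bigl(\alpha^iP_{<u}(\beta)-P'_{<u}(\beta)\bigr)
=-\beta^{-u}\bigl(\alpha^iP_{\ge u}(\beta)-P'_{\ge u}(\beta)\bigr)\in M.
\end{equation}
\end{definition}

\begin{lemma}\label{heights}
There is a constant $H\ge1$ with the following properties.
\begin{enumerate}
\item If $t\ge1$, $\supp Q\subseteq[0,t)$ and $\|Q\|_\infty\le D$, then $h(Q(\beta))\le Ht$.
\item For all $y\in M$, $i\ge1$ and $u\in\Z$, we have $h(\gamma_u)\le Hi$.
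\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many elements of $\Lambda$ have norm at most $D$. Hence there are constants $C_v\ge1$, equal to $1$ for all but finitely many $v$, such that every nonzero $Q$ with $\|Q\|_\infty\le D$ satisfies
$$|Q(\beta)|_v\le C_v\max_{j\in\supp Q}|\beta|_v^{\,j}.$$
At a finite place this is the ultrametric inequality. At an archimedean place we have $|\beta|_v\ne1$, and we sum a geometric series. In the situation of (1), it follows that $h(Q(\beta))\le t\,h(\beta)+\sum_v\log C_v$.

For (2), we use the first expression in \eqref{carry} when $|\beta|_v\ge1$ and the second when $|\beta|_v<1$. After distributing the factor $\beta^{-u}$, only powers of $\beta$ with $|\beta^j|_v\le1$ occur. Thus $|\gamma_u|_v\le C_v'\max(1,|\alpha|_v)^i$, where $C'_v=2C_v$ at the archimedean places and $C_v'=C_v$ at the others. Therefore $h(\gamma_u)\le i\,h(\alpha)+\sum_v\log C_v'$.
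\end{proof}

\section{Sparse windows}

In this section, we compare the reduced polynomials of $y$ and $\alpha^iy$ inside a window of exponents. A vanishing sum is called \textbf{minimal} if no proper nonempty subsum vanishes. We use the case $c=1$, $d=\frac12$ of \cite[Theorem 1]{Ev84}, which reads as follows.

\begin{theorem}[Evertse]\label{evertse}
For each $k\ge2$, there are only finitely many projective points $(y_1:\dotsb:y_k)$ given by nonzero $S$-integers $y_l\in\Bbbk$ such that $y_1+\dotsb+y_k=0$ is a minimal vanishing sum and
$$\sum_{l=1}^k\sum_{v\in S}\log|y_l|_v\le\tfrac12\,h(y_1:\dotsb:y_k).$$
\end{theorem}

\begin{cor}\label{units}
For each $k_0$ there is $E(k_0)\geq 0$ with the following property. Let $c_1u_1+\dotsb+c_ku_k=0$ be a minimal vanishing sum with $k\le k_0$, where the $c_l$ are nonzero elements of $M$ and the $u_l$ are $S$-units. Then for all $i\ne j$,
$$h(u_i/u_j)\le3\sum_{l=1}^kh(c_l)+E(k_0).$$
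\end{cor}

\begin{proof}
Put $y_l=c_lu_l$. The product formula gives
$$\sum_{v\in S}\log|y_l|_v=\sum_{v\in S}\log|c_l|_v\le h(c_l).$$
So either $h(y_1:\dotsb:y_k)\le2\sum_lh(c_l)$, or the point is one of the finitely many in Theorem \ref{evertse}. Let $E(k_0)$ bound the heights of those points for $k\le k_0$. The result follows from
$$h(u_i/u_j)\le h(y_1:\dotsb:y_k)+h(c_i)+h(c_j).\qedhere$$
\end{proof}

The constant $E$ depends on the number of terms, so we cannot treat every digit as a separate term. We instead group the digits into long blocks and treat each block as one coefficient.

\begin{definition}
Let $t\ge1$ be an integer. The \textbf{$t$-block} of index $k$ is the interval $[kt,(k+1)t)$. It is \textbf{occupied} by $y$ if it meets $Z(y)$. The set of indices of the occupied blocks is
$$Z_t(y)=\{\lfloor j/t\rfloor: j\in Z(y)\}.$$
\end{definition}

We now fix integers $A$ and $B$ such that
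$$\kappa(A-D-1)\ge6H+1,\qquad \kappa B\ge3H+1.$$
They do not depend on the parameter $K$ below, which enters the next proposition only through the size of the window and the threshold $t_0$.

\begin{proposition}\label{window}
For every integer $K\ge2$ there is an integer $t_0=t_0(K)\geq 1$ such that the following holds. Let $t\ge t_0$, $1\le i\le Kt$, $y\in M$ and $p\in\Z$, and suppose that $Z_t(y)$ has a point $q$ with $|q-p|\le DK$. Put
$$W=[p-AK,\,p+AK],\qquad m=\#(Z_t(y)\cap W),\qquad m'=\#(Z_t(\alpha^iy)\cap W).$$
Then $i\le B(m+m')t$.
\end{proposition}

\begin{proof}
Take $t_0\ge\max\{D,E(4AK+4)\}$. Since $A>D+1$, the indices $q-1,q,q+1$ lie in $W$. In particular $m\ge1$. Write
$$\rho(y)=\sum_kX^{kt}P_k,\qquad\rho(\alpha^iy)=\sum_kX^{kt}P'_k,$$
where $P_k$ and $P'_k$ have exponents in $[0,t)$. Let $u=(p-AK)t$ and $u'=(p+AK+1)t$. Comparing \eqref{carry} at $u$ and at $u'$, we get
\begin{equation}\label{relation}
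\sum_{k\in W}P_k(\beta)\,\alpha^i\beta^{kt}-\sum_{k\in W}P'_k(\beta)\,\beta^{kt}+\gamma_u\beta^u-\gamma_{u'}\beta^{u'}=0.
\end{equation}
We discard the terms that are zero. There remain at most $m$ terms in the first sum, which we call \textbf{old}, at most $m'$ terms in the second sum, which we call \textbf{new}, and at most two carry terms. This makes at most $4AK+4$ terms. Each is a coefficient in $M$ times the displayed monomial in $\alpha$ and $\beta$. By Lemma \ref{heights}, the coefficient has height at most $Ht$ for an old or new term, and at most $Hi\le HKt$ for a carry term.

Partition \eqref{relation} into minimal vanishing sums. Call one of these sums \textbf{central} if it contains an old term with index $k\in\{q-1,q,q+1\}$. We claim that some central sum contains a term that is not old.

Suppose otherwise. Let $V$ consist of $q-1$, $q$, $q+1$ and the indices of all terms of central sums, and put $Q=\sum_{k\in V}X^{kt}P_k$. If $k\in V$ is not the index of a term of a central sum, then $P_k(\beta)=0$. So $\alpha^iQ(\beta)$ is the total of the central sums, which is zero. On the other hand, the block of index $q$ contains a point $j\in Z(y)$. Since $t\ge D$, the polynomial $Q$ includes all terms of $\rho(y)$ with exponent in $[j-D,j+D]$. This contradicts Lemma \ref{reduced}(2) and proves the claim.

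Fix such a central sum, and an old term in it whose index $k$ satisfies $|k-q|\le1$. We apply Corollary \ref{units} to this sum, noting that $E(4AK+4)\le t\le(m+m')t$.

First suppose that the sum contains a carry term. As $|k-p|\le(D+1)K$, both $|kt-u|$ and $|kt-u'|$ are at least $(A-D-1)Kt$. Comparing the monomials of the old term and the carry term by \eqref{norm}, we obtain
$$(6H+1)Kt\le\kappa(A-D-1)Kt\le6HKt+(3H+1)(m+m')t.$$
Hence $i\le Kt\le(3H+1)(m+m')t\le B(m+m')t$.

Now suppose that the sum contains no carry term. Then it contains a new term, and the quotient of the two monomials is $\alpha^i$ times a power of $\beta$. This time the carries do not contribute to the bound, so
$$\kappa i\le(3H+1)(m+m')t.$$
Again $i\le B(m+m')t$.
\end{proof}

\section{Growth of the length}

In this section, we turn Proposition \ref{window} into a recursion. Fix a nonzero $x\in M$, and for $n\ge0$ put
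$$\nu_t(n)=\#Z_t(\alpha^nx)\ge1.$$
The idea is the following. Take a $Kt$-block occupied by $\alpha^nx$, and lower $n$ in steps of $t$. By Lemma \ref{reduced}(3), some nearby $t$-block is occupied at every step. By Proposition \ref{window}, the steps at which only a few nearby $t$-blocks are occupied lie close together. So at most of the $K$ steps, one occupied block has split into a number of smaller ones that is comparable to $K$.

\begin{proposition}\label{recursion}
Let $K\ge2$, $t\ge t_0(K)$ and $n\ge(K-1)t$. Then
$$\sum_{d=0}^{K-1}\frac1{\nu_t(n-dt)}\le\frac{3B(2A+1)(1+\log K)}{\nu_{Kt}(n)}.$$
\end{proposition}

\begin{proof}
Some residue class modulo $2A+1$ contains at least $\nu_{Kt}(n)/(2A+1)$ points of $Z_{Kt}(\alpha^nx)$. In each of the corresponding $Kt$-blocks, choose one occupied $t$-block. This gives a set $\mathcal P\subseteq Z_t(\alpha^nx)$ with
$$\#\mathcal P\ge\frac{\nu_{Kt}(n)}{2A+1}$$
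whose points are more than $2AK$ apart. For $p\in\mathcal P$ and $0\le d<K$, let
$$m_p(d)=\#\bigl(Z_t(\alpha^{n-dt}x)\cap[p-AK,p+AK]\bigr).$$
These windows are disjoint, so $\nu_t(n-dt)\ge\sum_{p\in\mathcal P}m_p(d)$.

Fix $p\in\mathcal P$. By Lemma \ref{reduced}(3), every point of $Z(\alpha^nx)$ is within $DKt$ of $Z(\alpha^{n-dt}x)$. Hence $Z_t(\alpha^{n-dt}x)$ has a point within $DK$ of $p$, and $m_p(d)\ge1$. For $0\le d'<d<K$, we may therefore apply Proposition \ref{window} with $y=\alpha^{n-dt}x$ and $i=(d-d')t$. It gives
$$d-d'\le B\bigl(m_p(d)+m_p(d')\bigr).$$
Consequently, for each $m\ge1$, at most $2Bm+1\le3Bm$ values of $d$ satisfy $m_p(d)\le m$. The $l$-th smallest of the numbers $m_p(0),\dotsc,m_p(K-1)$ is thus at least $l/(3B)$, and
$$\sum_{d=0}^{K-1}\frac1{m_p(d)}\le3B(1+\log K).$$
By the inequality between the arithmetic and harmonic means,
$$\sum_{d=0}^{K-1}\frac1{\nu_t(n-dt)}\le\frac1{(\#\mathcal P)^2}\sum_{p\in\mathcal P}\sum_{d=0}^{K-1}\frac1{m_p(d)}\le\frac{3B(1+\log K)}{\#\mathcal P}.\qedhere$$
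\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Choose $K\ge2$ so large that $3B(2A+1)(1+\log K)\le K^\varepsilon$, and let $t=t_0(K)$. Neither choice depends on $x$. We claim that for $s\ge0$ and $n\ge(K^s-1)t$,
\begin{equation}\label{iterate}
\sum_{l=0}^{K^s-1}\frac1{\nu_t(n-lt)}\le\frac{K^{\varepsilon s}}{\nu_{K^st}(n)}.
\end{equation}
This is trivial for $s=0$. To pass from $s$ to $s+1$, write $l=dK^s+l'$ with $0\le d<K$ and $0\le l'<K^s$. We bound the sum over $l'$ by \eqref{iterate} at $n-dK^st$, and then the sum over $d$ by Proposition \ref{recursion} with block length $K^st$. This proves the claim.

The right side of \eqref{iterate} is at most $K^{\varepsilon s}$. Summing over the $t$ integers $n$ in $[(K^s-1)t,K^st)$, we obtain
$$\sum_{n=0}^{K^st-1}\frac1{\nu_t(n)}\le tK^{\varepsilon s}.$$
By Lemma \ref{reduced}(1), we have $\nu_t(n)\le\|\rho(\alpha^nx)\|_1\le D\,\ell(\alpha^nx)$. Taking $s$ with $N\le K^s<KN$ proves the theorem with $C=DtK^\varepsilon$.
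\end{proof}

At most $CN^{1-\delta+\varepsilon}$ exponents $n<N$ can satisfy $\ell(\alpha^nx)\le N^{1-\delta}$. Choosing $\varepsilon<\delta<1$, we see that for each nonzero $x\in M$ and each $\delta>0$,
\begin{equation}\label{almost}
\ell(\alpha^nx)\ge n^{1-\delta}\qquad\text{for almost all }n.
\end{equation}
This completes the proof of Theorem \ref{main}. Other choices of $\alpha$ and $\beta$ give results on the Fibonacci numbers $F_n$.

\begin{cor}\label{fib}
Let $a,b\ge2$ be integers and let $0<\delta<1$. For almost all $n$, the following hold.
\begin{enumerate}
\item Every expression of $a^n$ as a sum of Fibonacci numbers has at least $n^{1-\delta}$ terms.
\item We have $z_b(F_n)\ge n^{1-\delta}$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\varphi=(1+\sqrt5)/2$ and $\bar\varphi=-\varphi^{-1}$, so that $\sqrt5F_k=\varphi^k-\bar\varphi^k$. Being a unit of infinite order, $\varphi$ is multiplicatively independent of $a$ and of $b$.

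For (1), take $\beta=\varphi$, $\Lambda=\Z$, $\alpha=a$ and $x=\sqrt5=2\varphi-1$. If $a^n$ is a sum of $z$ Fibonacci numbers, then $\ell(a^nx)\le2z$. Now apply \eqref{almost} with $\delta/2$.

For (2), take $\beta=b$, $\Lambda=\Z\oplus\Z\varphi$ and $\alpha=\varphi$. For fixed $i\ge1$, the identity $F_i\varphi^n=F_{n+i}-\bar\varphi^iF_n$ gives
$$\ell(F_i\varphi^n)\le C_i\bigl(z_b(F_n)+z_b(F_{n+i})\bigr)$$
with $C_i$ independent of $n$. Let $\mathcal E$ be the set of $n\geq 1$ for which (2) fails. By \eqref{almost} with $x=F_i$ and $\delta/2$, the set of $n$ with $n,n+i\in\mathcal E$ has density zero. Removing these sets from $\mathcal E$ for $1\le i<K$ leaves a set whose points are at least $K$ apart. So $\mathcal E$ has upper density at most $1/K$ for every $K$.
\end{proof}

\section{Occurrences of a word}

In this section, we prove Theorem \ref{words}. We return to multiplicatively independent integers $\alpha=a$ and $\beta=b$, with $\Lambda=\Z$. For any fixed $q$, estimate \eqref{almost} will supply many $j$ for which $a^n/b^j$ is far from all fractions with denominator $q$. We show that each such $j$ forces a nearby occurrence of $w$ in most of the next few powers of $a$.

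Let $\T=\R/\Z$ and $\N=\{0,1,\dotsc\}$. If $w$ has $|w|$ digits and is the base $b$ expansion of the integer $k$, possibly with leading zeros, let $I\subset\T$ be the open arc $(kb^{-|w|},(k+1)b^{-|w|})$. Put
$$\Omega=\{\theta\in\T: b^j\theta\notin I\text{ for all }j\ge0\}.$$
This set is closed and satisfies $b\Omega\subseteq\Omega$. It has Lebesgue measure zero because almost every number is normal in base $b$. We use the following theorem, proved by Host for coprime $a$ and $b$ \cite{Ho95} and by Hochman and Shmerkin in general \cite{HS15}.

\begin{theorem}[Host, Hochman--Shmerkin]\label{host}
Let $\mu$ be a probability measure on $\T$ that is invariant, ergodic and of positive entropy under multiplication by $b$. Then for $\mu$-almost every $\theta$, the sequence $(a^i\theta)_{i\ge0}$ is equidistributed for Lebesgue measure.
\end{theorem}

The passage to a difference set in the next proof is an idea of Furstenberg \cite{Fu67}.

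\begin{lemma}\label{finite}
For every $\eta>0$ there is $K\ge1$ such that the set
$$\Theta_K=\bigl\{\theta\in\T: a^i\theta\in\Omega\text{ for at least }\eta K\text{ integers }i\in[0,K)\bigr\}$$
is finite.
\end{lemma}

\begin{proof}
For $U\subseteq\N$, let $\Omega(U)$ be the set of $\theta$ with $a^i\theta\in\Omega$ for all $i\in U$, and let $\Delta(U)=\Omega(U)-\Omega(U)$. Both sets are closed and are mapped into themselves by $b$. We identify subsets of $\N$ with points of $\{0,1\}^\N$ and put
$$\mathcal Y=\bigl\{(U,s)\in\{0,1\}^\N\times\T:\ b^\sigma\bmod1\in\Delta(U)\text{ for every real }\sigma\equiv s\ (\mathrm{mod}\ 1)\bigr\}.$$
If $U_k\to U$, then every limit point of a sequence $\theta_k\in\Omega(U_k)$ lies in $\Omega(U)$. It follows that $\mathcal Y$ is compact. Writing $U'=\{i\in\N:i+1\in U\}$, we have $a\Omega(U)\subseteq\Omega(U')$. Hence the continuous map $\tau(U,s)=(U',s+\log_ba)$ sends $\mathcal Y$ into itself.

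Suppose that every $\Theta_K$ is infinite. For each $K$ there is then a set $U_K\subseteq[0,K)$ with $\#U_K\ge\eta K$ and $\Omega(U_K)$ infinite. So $\Delta(U_K)$ contains a sequence of positive numbers tending to $0$. Write these as $b^{\sigma_k-n_k}$ with $\sigma_k\in[0,1)$ and integers $n_k\to\infty$, and let $s_K$ be a limit point of $(\sigma_k)$. For each $j\in\Z$, we have $b^{\sigma_k+j}\bmod 1\in\Delta(U_K)$ as soon as $n_k\ge-j$. Therefore $(U_K,s_K)\in\mathcal Y$.

Let $\pi$ be a weak limit point of the uniform measures on the orbit segments $\tau^i(U_K,s_K)$, $0\le i<K$. It is a $\tau$-invariant probability measure on $\mathcal Y$, and it gives mass at least $\eta$ to the clopen set where $0\in U$. By the ergodic theorem, $U$ has positive density with positive $\pi$-probability. Since $\log_ba$ is irrational, the second marginal of $\pi$ is Lebesgue measure. So for $\pi$-almost every $(U,s)$, the numbers $b^\sigma$ with $\sigma\equiv s$ are dense modulo $1$. We conclude that there is a set $U$ of positive density with $\Delta(U)=\T$.

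If $\Omega(U)$ meets $N_k$ of the $b$-adic intervals of length $b^{-k}$, then $\Delta(U)$ is covered by $N_k^2$ arcs of length $2b^{-k}$. Thus $N_k^2\ge b^k/2$, and multiplication by $b$ has positive topological entropy on $\Omega(U)$. By the variational principle, $\Omega(U)$ carries an ergodic invariant measure of positive entropy. Theorem \ref{host} now gives $\theta\in\Omega(U)$ such that $(a^i\theta)$ is equidistributed. As $\Omega$ is closed and null, the set of $i$ with $a^i\theta\in\Omega$ has density zero. But this set contains $U$, a contradiction.
\end{proof}

For a positive integer $m$, we define the finite set
$$L(m)=\Bigl\{j\ge1:\dist(mb^{-j},\Z)\ge\tfrac1{b+1}\Bigr\}.$$

\begin{lemma}\label{positions}
We have $\ell(m)\le(b+1)\,\#L(m)$.
\end{lemma}

\begin{proof}
Let $\theta_j\in[-\frac12,\frac12)$ be congruent to $mb^{-j}$ modulo $1$, and put $c_j=b\theta_{j+1}-\theta_j$ for $j\ge0$. Each $c_j$ is an integer with $|c_j|\le(b+1)/2$, and it vanishes unless $j$ or $j+1$ lies in $L(m)$. Since $\theta_0=0$ and $b^j\theta_j=m$ for large $j$, the sum $\sum_jc_jb^j$ telescopes to $m$.
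\end{proof}

\begin{proof}[Proof of Theorem \ref{words}]
We may assume that $\delta<1$. Let $\mathcal E$ be the set of $n$ for which $w$ occurs fewer than $n^{1-\delta}$ times in $a^n$. Fix $\eta>0$, and take $K$ from Lemma \ref{finite}. The set $\Theta_K$ is finite and is mapped into itself by $b$, so its points are rational. Let $q\geq 1$ be a common denominator for them.

For $J\ge1$, say that an integer $i\in[0,K)$ \textbf{fails} for $\theta$ if $b^la^i\theta\notin I$ for all $0\le l<J$. The set of $\theta$ for which at least $\eta K$ integers fail is closed, and these sets decrease to $\Theta_K$ as $J\to\infty$. The compact set
$$\mathcal C=\Bigl\{\theta\in\T:\dist(q\theta,\Z)\ge\tfrac1{b+1}\Bigr\}$$
is disjoint from $\Theta_K$. We can therefore fix $J$ so that fewer than $\eta K$ integers fail for each $\theta\in\mathcal C$.

Let $n\ge0$ and $L=L(qa^n)$. For each $j\in L$, the point $a^nb^{-j}\bmod1$ lies in $\mathcal C$. By counting pairs $(i,j)$, all but at most $2\eta K$ of the integers $i\in[0,K)$ fail for at most half of the $j\in L$. Fix such an $i$. Each $j\in L$ for which it does not fail gives an integer $j'\in(j-J,j]$ with
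$$a^{n+i}b^{-j'}\bmod1\in I.$$
In this way we obtain at least $\#L/(2J)$ distinct integers $j'$. They are positive because $0\notin I$, and they are at most $\log_b\bigl((b+1)qa^n\bigr)$ by the definition of $L$. So all but at most $C_2$ of them lie between $|w|$ and the number of digits of $a^{n+i}$, where $C_2$ depends only on $b$, $q$ and $w$. For each of the remaining $j'$, the digits of $a^{n+i}$ in positions $j'-1,\dotsc,j'-|w|$ spell $w$. By Lemma \ref{positions}, the number of occurrences of $w$ in $a^{n+i}$ is at least
$$\frac{\ell(qa^n)}{2J(b+1)}-C_2.$$

By \eqref{almost} with $x=q$ and $\delta/2$, this quantity exceeds $(n+K)^{1-\delta}$ for almost all $n$. Hence $\#(\mathcal E\cap[n,n+K))\le2\eta K$ for almost all $n$. Averaging over $n$ shows that $\mathcal E$ has upper density at most $2\eta$. Since $\eta$ was arbitrary, $\mathcal E$ has density zero.
\end{proof}

\end{document}
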